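# The Complexity of Inexact Derivative-Free Bilevel Learning in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bilevel learning chooses the parameters of a variational model by minimizing a nonconvex loss which can only be evaluated approximately. Ehrhardt and Roberts proved that $O(\epsilon^{-2})$ inexact evaluations suffice to find an $\epsilon$-stationary point. Under the same assumptions, and for a fixed number $d$ of parameters, we give a randomized derivative-free algorithm which needs $O(\epsilon^{-2d/(d+4)})$ evaluations in expectation. For every $d\ge3$ this improves the best known exponent, $2(d-1)/(d+1)$. We prove that the new bound is optimal up to a constant for $d\ge7$, and up to a factor $\epsilon^{-o(1)}$ for $d=6$, even against algorithms with exact derivatives. If the size of the level set is unrestricted, we show that $\Omega(\epsilon^{-2})$ queries are necessary already in dimension seven. For $d=3,4,5$ we prove new lower bounds, but a gap remains.

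## 1 Introduction

A variational reconstruction method returns the minimizer of an energy, and its quality depends on parameters $\theta\in\mathbb R^d$ such as regularization weights. Bilevel learning fits these parameters to examples $x_1,\dots,x_n$ through the upper-level problem
$$\min_{\theta\in\mathbb R^d} f(\theta):=\frac1n\sum_{i=1}^n\|\hat x_i(\theta)-x_i\|^2+\mathcal J(\theta),\tag{1}$$
where $\mathcal J\ge0$ is a known regularizer and the reconstructions solve the lower-level problems
$$\hat x_i(\theta):=\arg\min_x\Phi_i(x,\theta).\tag{2}$$
Evaluating $f$ takes $n$ iterative solves, so it is expensive and never exact.

Ehrhardt and Roberts [1] analyzed a derivative-free optimization (DFO) method which controls the accuracy of these solves. They assume that the initial level set of $f$ is bounded and that the residuals have a Lipschitz Jacobian near it. Their main theorem shows that $O(\epsilon^{-2})$ evaluations produce an $\epsilon$-stationary point, meaning one with $\|\nabla f(\theta)\|<\epsilon$. This costs $O(\epsilon^{-2}\log(1/\epsilon))$ lower-level iterations, and they argue informally that this count is tight for their method.

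Later derivative-free and bilevel bounds, such as [2, 3], retain the exponent $2$. It cannot be lowered if $d$ may grow with $1/\epsilon$ [4, 5]. However, $d$ is set by the model, and in the experiments of [1] it lies between $1$ and $64$.

**Aim:** Determine how many evaluations are needed to solve (1) to accuracy $\epsilon$ when $d$ is fixed.

### 1.1 Stationary points in fixed dimension

This question has been studied for exact oracles, mostly on the unit cube. Vavasis [6] obtained $O(\epsilon^{-2d/(d+2)})$ queries by starting gradient descent at the best point of a grid. Bubeck and Mikulincer [7] improved this to $O(\epsilon^{-2(d-1)/(d+1)}\log(1/\epsilon))$. Hollender and Zampetakis [8] obtained $O(\epsilon^{-(d-1)/2})$ on the cube and $O(\epsilon^{-(d-1)})$ on $\mathbb R^d$.

To our knowledge, the best lower bounds for unrestricted algorithms in fixed dimension are those inherited from the plane. Up to logarithms, they are $\epsilon^{-1/2}$ on the cube [6, 7] and $\epsilon^{-1}$ on $\mathbb R^d$ [8]. Recent work treats few rounds of adaptivity [9] and higher-order smoothness [10], without changing these exponents. The case $d\ge3$ is posed as an open problem in [7, 8]. It is also asked in [7] whether the $\Omega(\epsilon^{-2})$ bound of [4] holds in much smaller dimension.

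### 1.2 Contributions

The table gives the exponent of $1/\epsilon$ for a level set of bounded size. The rows from earlier work refer to the cube.

| $d$ | 3 | 4 | 5 | 6 | $\ge7$ |
|---|---|---|---|---|---|
| Upper bound [7, 8] | $1$ | $6/5$ | $4/3$ | $10/7$ | $2(d-1)/(d+1)$ |
| Theorem 1 (upper) | $6/7$ | $1$ | $10/9$ | $6/5$ | $2d/(d+4)$ |
| Theorem 2 (lower) | $15/22$ | $6/7$ | $35/34$ | $6/5$ | $2d/(d+4)$ |
| Lower bound [6, 7] | $1/2$ | $1/2$ | $1/2$ | $1/2$ | $1/2$ |

For $d\le6$ our lower bounds lose an arbitrarily small amount in the exponent.

**A faster inexact algorithm.** We combine the random warm start of Aldous [11] with the comparison of grid values and descent steps used in [6, 7]. The additional step is a search through one connected component of a small sublevel set.

**Optimality.** For $d\ge7$ we determine the complexity up to a constant, jointly in the accuracy, the smoothness, the initial value and the size of the level set. In particular, gradient descent is optimal on $\mathbb R^7$.

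**A multiscale hard instance.** Hiding a stationary point at the end of a valley goes back to [6–8]. We also use resampled paths and a clock coordinate, as Aaronson [12] and Zhang [13] do for discrete local search, and a coupling with a truncated oracle in the style of [4]. The difficulty specific to smooth functions is that a deep valley must be wide, and a wide valley can be followed in long steps. We overcome this by nesting valleys of many widths, without creating any other stationary points.

### 1.3 Structure

Section 2 states the assumptions. Section 3 presents the algorithm and its analysis, and Section 4 proves the lower bounds.

### 1.4 Notation

We write $\|\cdot\|$ for the Euclidean or operator norm and $z_+=\max(z,0)$. A function is $L$-smooth if its gradient is $L$-Lipschitz. Hessian bounds for such functions hold almost everywhere. Unless stated otherwise, $c$, $C$ and the constants in $O(\cdot)$ depend only on $d$.

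## 2 Lower-Level Problem

**Assumption 1.** Each $\Phi_i(\cdot,\theta)$ is $\mu_i$-strongly convex and $L_i$-smooth, and $\partial_x\Phi_i$ is continuous in $(x,\theta)$.

**Assumption 2.** The level set $\mathcal S=\{\theta:f(\theta)\le f(\theta^0)\}$ lies in $\theta^0+[-D,D]^d$, and $f$ is $L$-smooth on every ball of radius $\Delta_{\max}$ centered in $\mathcal S$.

Both follow from the assumptions of [1]. Unlike the method of [1], ours takes $L$ and $D$ as inputs.

**Lemma 1.** Suppose Assumption 1 holds, $\theta$ lies in a fixed compact set, and $0<\delta_f\le1/2$. Then a value $\tilde f(\theta)$ with $|\tilde f(\theta)-f(\theta)|\le\delta_f$ can be computed in $O(n\log(1/\delta_f))$ lower-level gradient steps. The constant depends on the problem and on the compact set.

*Proof.* Strong convexity gives $\|x-\hat x_i(\theta)\|\le\|\partial_x\Phi_i(x,\theta)\|/\mu_i$. Hence $\hat x_i$ is continuous, and so bounded on the compact set. This computable bound overestimates the error by a factor of at most $L_i/\mu_i$.

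Gradient descent with step $1/L_i$ contracts the squared error by $1-\mu_i/L_i$ per step [14, Theorem 10.29]. It therefore certifies $\|\tilde x_i-\hat x_i(\theta)\|\le\delta_x$ after $O(\log(1/\delta_x))$ steps. Using $\tilde x_i$ in (1) causes an error of at most $2\delta_x\max_i\|\tilde x_i-x_i\|+\delta_x^2$, so $\delta_x$ of order $\delta_f$ suffices. ∎

## 3 A Randomized Inexact DFO Algorithm

Set
$$f_0=f(\theta^0),\qquad P_1=\frac{Lf_0}{\epsilon^2},\qquad P_2=\frac{LD}{\epsilon},\qquad P=P_2^{2d/(d+4)},$$
$$h=\frac{\epsilon\sqrt P}{L},\qquad \eta=Ldh^2,\qquad \delta_f=\frac{\epsilon^2}{256Ld}.$$
We assume that $\epsilon\le LD$ and $h\sqrt d\le\Delta_{\max}$, which holds for all small $\epsilon$. Then $h\ge\epsilon/L$ and $\delta_f\le\eta/4$. All evaluations have accuracy $\delta_f$. They are stored, and their errors may otherwise be arbitrary.

A *descent step* at $\theta$ forms the forward-difference gradient $g$ with spacing $\epsilon/(8L\sqrt d)$. If $\|g\|\le3\epsilon/4$, the whole algorithm stops and returns $\theta$. Otherwise the step moves to $\theta-\epsilon g/(2L\|g\|)$.

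A *cell* is a closed cube of side $h$ of the lattice $\theta^0+h\mathbb Z^d$. Two cells are adjacent if they intersect. Let $G$ be the set of lattice points in $\theta^0+[-D,D]^d$. Since $D/h=P^{2/d}$, we have $|G|=O(P^2)$.

> **Algorithm 1.**
>
> 1. Evaluate $\tilde f$ at $\theta^0$ and at $\lceil P\rceil$ independent uniform points of $G$. Let $\bar f$ be the least value found. If $\bar f<\tilde f(\theta^0)-\eta$, let $\theta^1$ attain it. Otherwise let $\theta^1=\theta^0$.
> 2. Take $\lceil36L\eta/\epsilon^2\rceil$ descent steps from $\theta^1$, reaching $\theta^2$.
> 3. Call a lattice point *low* if its value $\tilde f$ is at most $\bar f-\eta$, and call a cell low if it has a low vertex. Starting from a cell containing $\theta^2$, explore its connected component of low cells. Let $\theta^3$ minimize $\tilde f$ over the vertices of this component.
> 4. Take descent steps from $\theta^3$ until one of them stops.

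Our first main result is the following.

**Theorem 1.** Suppose Assumption 2 holds. Then Algorithm 1 always returns an $\epsilon$-stationary point, and its expected number of evaluations is
$$O\big((LD/\epsilon)^{2d/(d+4)}\big).$$
Alternating its evaluations with those of plain descent from $\theta^0$ gives $O(1+\min\{P_1,P\})$ expected evaluations.

### 3.1 Convergence and Worst-Case Complexity

**Lemma 2.** If a descent step at $\theta\in\mathcal S$ stops, then $\|\nabla f(\theta)\|<\epsilon$. Otherwise $f$ decreases along the whole step, by at least $\epsilon^2/(6L)$ in total.

*Proof.* With spacing $a=\epsilon/(8L\sqrt d)$, each entry of $g$ has error at most $La/2+2\delta_f/a=La$. Thus $\|g-\nabla f(\theta)\|\le\epsilon/8$, which proves the first claim.

If the step is taken, the slope of $f$ at distance $s\le\epsilon/(2L)$ along it is at most $-5\epsilon/8+Ls<0$. Integrating gives a decrease of at least $3\epsilon^2/(16L)$. ∎

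**Lemma 3.** Every cell containing a point $z\in\mathcal S$ has a vertex $v$ with $\tilde f(v)\le f(z)+\eta$.

*Proof.* Since $z$ is a convex combination of the vertices, one of them satisfies $\nabla f(z)^T(v-z)\le0$. For this vertex, $\tilde f(v)\le f(z)+Ldh^2/2+\delta_f$. ∎

*Proof of Theorem 1.* Step 1 gives $\theta^1\in\mathcal S$ and $f(\theta^1)\le\bar f+2\eta$. Unless the algorithm stops in Step 2, Lemma 2 gives $f(\theta^2)\le\bar f-4\eta$. By Lemma 3 the starting cell in Step 3 is low, and $f(\theta^3)\le\bar f-2\eta$.

Every point $z$ on the polygonal path of Step 4 satisfies $f(z)\le\bar f-2\eta$, and so lies in $\mathcal S$. By Lemma 3, every cell meeting this path is low. The path is connected and starts in the explored component, so all these cells belong to that component. Applying Lemma 3 again,
$$f(z)\ge\tilde f(\theta^3)-\eta\ge f(\theta^3)-2\eta .$$
Step 4 therefore stops after at most $12L\eta/\epsilon^2$ moves. Since $L\eta/\epsilon^2=dP$, Steps 1, 2 and 4 use $O(P)$ evaluations.

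Step 3 uses $O(1)$ evaluations for each low point. A low point $v$ has $f(v)<\bar f-\delta_f$, so its true value is below those of $\theta^0$ and of all the samples. In particular $v\in G$. Order $G$ by true value. The $j$th point is strictly below all the samples with probability at most $(1-j/|G|)^{\lceil P\rceil}$. Summing over $j$, the expected number of low points is at most $|G|/P=O(P)$.

Finally, $f\ge0$, so plain descent stops after at most $6P_1$ moves. ∎

### 3.2 Estimating the Lower-Level Work

All evaluation points lie in a fixed compact set, so Lemma 1 applies.

**Corollary 1.** Under Assumptions 1 and 2, Algorithm 1 uses $O(n\,\epsilon^{-2d/(d+4)}\log(1/\epsilon))$ lower-level gradient steps in expectation as $\epsilon\to0$. The constant depends on the problem.

## 4 Lower Complexity Bounds

We now allow a much stronger oracle. A query at $\theta$ returns the *germ* of $f$ at $\theta$, that is, everything shared by all functions which agree with $f$ near $\theta$. This includes the exact value and all derivatives that exist.

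**Theorem 2.** Let $d\ge3$ and $\zeta\in(0,1)$, and suppose that $\min\{P_1,P_2\}$ exceeds a constant depending on $d$ and $\zeta$. There is a random $L$-smooth function $f:\mathbb R^d\to[f_0/2,\infty)$, with $f(0)=f_0$ and $\{f\le f_0\}\subset[-D,D]^d$, which has the following property. Any randomized algorithm that outputs an $\epsilon$-stationary point with probability at least $1/2$ needs at least
$$c\,\min\{P_1,\;P_2^{2d/(d+4)}\}\qquad\text{queries if } d\ge7,$$
$$\min\{P_1^{(d+2)/8},\;P_2^{d(d+2)/(6d+4)}\}^{1-\zeta}\qquad\text{queries if } 3\le d\le6.$$
Moreover, $f$ is the objective of a problem (1)–(2) which satisfies the assumptions of [1]. The same bounds hold for queries to its lower-level objective.

**Corollary 2.** For $d\ge7$ and large $P_1,P_2$, the randomized complexity of finding an $\epsilon$-stationary point is
$$\Theta\Big(\min\Big\{\frac{Lf_0}{\epsilon^2},\ \Big(\frac{LD}{\epsilon}\Big)^{2d/(d+4)}\Big\}\Big),$$
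both for inexact values and for exact derivatives. If $D$ is unrestricted, both the deterministic and the randomized complexity are $\Theta(Lf_0\epsilon^{-2})$.

We work in units where $L$ and $\epsilon$ are of order one. Write $m=d-1$ and denote points by $(t,u)\in\mathbb R\times\mathbb R^m$. The hard function is built from $H(t,u)-t$, where $H\ge0$ is the height above a valley floor which descends with unit slope.

We alternate two operations. A *chain* places several valleys one after another, at random positions. A *room* surrounds a chain with a wide floor and hides its exit, so that it can be used inside a deeper chain. At the end we fold the valley into a cube.

### 4.1 Valley Profiles

Let $\operatorname{Box}(\varrho)=\prod_k[-\varrho_k,\varrho_k]$. Fix a smooth nondecreasing $S:[0,1]\to[0,1]$ with $S'\le2$, equal to $0$ near $0$ and to $1$ near $1$. Define
$$\mathcal DH=\partial_tH+\|\nabla_uH\|_1=\max_{\|e\|_\infty\le1}(\partial_tH+e^T\nabla_uH).$$
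Note that $\|\nabla(H-t)\|_1\ge\mathcal DH-1$.

We need a smoothed minimum. Let $\sigma(z)=z-\frac12(z-\frac12)_+^2$ for $z\le\frac32$, and $\sigma(z)=1$ otherwise. For $x>0$ and $y\ge0$, put $M(x,y)=x\,\sigma(y/x)$. Then $M=y$ if $y\le x/2$, and $M=x$ if $y\ge3x/2$.

In between, with $z=y/x$, the partial derivatives are $M_1=(z^2-\frac14)/2$ and $M_2=\frac32-z$. Hence, everywhere,
$$M_1,M_2\ge0,\qquad \tfrac78\le M_1+M_2\le1,\qquad M\ge\tfrac78\min\{x,y\},\qquad \|\nabla^2M\|\le C/x.\tag{3}$$
Consequently, $M(X,Y)$ has Hessian $O(1)$ at any point where the functions $X,Y$ have Hessians $O(1)$ and gradients $O(\sqrt X)$.

**Definition 1 (Profile).** A *profile* of scale $w\ge20$, length $\ell$, radius $B$ and endpoint $\xi$ is a continuous function $H:[0,\ell]\times\mathbb R^m\to[0,w^2]$ with the following properties.

- **(P1)** $H=\min\{\|u\|^2,w^2\}$ near $t=0$, and $H=\min\{\|u-\xi\|^2,w^2\}$ near $t=\ell$. Also $H=w^2$ whenever $\|u\|_\infty\ge B$.
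- **(P2)** On $\{H<w^2\}$ the gradient is locally Lipschitz, with $\|\nabla H\|\le\Lambda_1w$, $\|\nabla^2H\|\le\Lambda_2$ and $\|\nabla(H-t)\|_1\ge1$.
- **(P3)** On $\{w^2/10<H<w^2\}$ we have $\|\nabla^2H\|\le\Lambda_1$ and $\mathcal DH\ge4$.

Its *support* is the closure of $\{H<w^2\}$.

The constants $\Lambda_1\le\Lambda_2$ depend only on $d$. We choose $\Lambda_1$ large enough for the explicit formulas below, and then choose $\Lambda_2$ from Lemma 4. Property (P3) is what prevents the constants from growing under nesting.

A *link* is a function $H=\min\{\|u-\gamma(t)\|^2,w^2\}$, where $\|\gamma'\|_\infty\le\frac12$ and $\|\gamma''\|=O(1/w)$. It satisfies (P2) and (P3). Indeed, on $\{H<w^2\}$ its Hessian is $O(1)$, and
$$\mathcal DH\ge\|u-\gamma\|_1,\qquad \|\nabla(H-t)\|_1=|1+2\gamma'^T(u-\gamma)|+2\|u-\gamma\|_1\ge1.$$

**Lemma 4.** Let $H$ be a profile, and let $A:[0,\ell]\to[w^2/4,w^2/2]$ satisfy $5\le A'\le C_Aw$ and $|A''|\le C_A$. Then $\hat H=M(A(t),H)$ is continuously differentiable, equals $A$ where $H\ge3w^2/4$, and satisfies
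$$\|\nabla(\hat H-t)\|_1\ge1,\qquad \|\nabla\hat H\|\le\max\{A',\Lambda_1w\},\qquad \|\nabla^2\hat H\|\le\max\{\Lambda_2,C'\}.$$
Here $C'$ depends only on $d$, $\Lambda_1$ and $C_A$.

*Proof.* Where $\hat H=H$ or $\hat H=A$, the claims are immediate. Elsewhere $w^2/8\le H\le3w^2/4$, so (P3) applies. Then (3) gives the derivative bounds and $\mathcal D\hat H=M_1A'+M_2\mathcal DH\ge7/2$. ∎

We take $\Lambda_2$ to be at least $\Lambda_1$ and at least the value of $C'$ for $C_A=1$.

### 4.2 Chains

**Definition 2 (Course).** A *course* is a random triple $(H,H^0,Z)$ such that:

- $H$ is a profile with deterministic scale, length and radius, and with a random endpoint $\xi$;
- the *preview* $H^0$ is a function on the same domain which is independent of $\xi$;
- the *goal* $Z$ is a closed set containing $\{(\ell,u):\|u-\xi\|\le w\}$, and $H=H^0$ outside $Z$.

The course has *footprint* $v\ge(2w)^m$ if every slice $t=\text{const}$ of its support has volume at most $v$.

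A *strategy* deterministically chooses successive points, each from the germs of $H^0$ at the earlier ones. Let $T\ge1$ be the index of its first point in $Z$. For an integer $q\ge1$, the course has *hardness* $q$ and *error* $\delta$ if every strategy satisfies
$$\frac{\mathbb E\,(q-T)_+}{q}+(q-1)\sup_u\mathbb P(\|\xi-u\|\le2w)\le\delta.\tag{4}$$

Every course has hardness $1$ with error $0$. The *trivial course* has $\ell=1$, $H=H^0=\min\{\|u\|^2,w^2\}$, and $Z$ equal to the whole domain. Its radius is $w$ and its footprint is $(2w)^m$.

**Lemma 5.** Consider a course with parameters $w,\ell,B,v,q,\delta$. Let $K\ge1$ be an integer and let $B_+\ge2B$. There is a course with the same scale and footprint, and with
$$\text{length }K(\ell+6B_+),\qquad\text{radius }B_+,\qquad\text{hardness }Kq,\qquad\text{error }\delta+CKqv/B_+^m.$$
Its endpoint is uniform on $[-B_+/2,B_+/2]^m$. We call it a *chain*.

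*Proof.* Take $K$ independent copies of the course, with endpoints $\xi^i$. Let $c_0=0$, and let $c_1,\dots,c_K$ be independent and uniform on $[-B_+/2,B_+/2]^m$.

Block $i$ consists of copy $i$ translated by $c_{i-1}$, followed by a link of length $6B_+$ with
$$\gamma=(1-S)(c_{i-1}+\xi^i)+Sc_i.$$
Here $S$ is rescaled to the time interval of the link. Concatenating the blocks gives a profile $H$ of the stated length, radius and footprint.

Let $Z^i$ be the translated goal of copy $i$, and let $Y_i$ be the support of link $i$. The new goal is $Y_K$. The new preview equals $H$ before the last link and $w^2$ afterwards, so it is independent of the endpoint $c_K$.

Fix a strategy. We simulate it in $K$ stages. In stage $i$, let it continue for $q$ *trial queries*. These are answered using $H$ on blocks before $i$, the translated preview on copy $i$, and $w^2$ afterwards.

Retain the trial queries up to and including the first one in $Z^i\cup Y_i$, or all of them if there is none. Let $T_i\le q$ be the number retained. Answer the last retained query instead from $H$ on blocks $1,\dots,i$ and $w^2$ afterwards. Then start the next stage.

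The trial queries of stage $i$ depend only on the earlier blocks and on the preview of copy $i$. They are therefore independent of $\xi^i$, of $c_i,\dots,c_K$, and of the later copies. This gives two estimates.

First, a trial query of stage $i$ lies in the support of a block $j>i$ with probability at most $Cv/B_+^m$. Its time coordinate belongs to at most two copies or links. Copy $j$ is translated by the uniform vector $c_{j-1}$, and in link $j$ one of $c_{j-1},c_j$ has weight at least $1/2$. Thus the event $\mathcal E$ that some trial query meets the support of a later block has probability at most $CKqv/B_+^m$.

Second, a trial query of stage $i$ lies in $Y_i$ with probability at most
$$Cv/B_+^m+\sup_u\mathbb P(\|\xi^i-u\|\le2w).$$
Use the randomness of $c_i$ when $S\ge1/2$, and that of $\xi^i$ otherwise.

Given the earlier blocks, the trial queries form a strategy for copy $i$. Only the first $q-1$ of them can shorten the stage. So (4) and the second estimate give
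$$\mathbb E(q-T_i)\le q\,(\delta+Cqv/B_+^m).$$

Outside $\mathcal E$, the retained queries are those of the real run, and only the very last can lie in $Y_K$. Hence
$$(Kq-T)_+\le\sum_i(q-T_i)+Kq\,\mathbf 1_{\mathcal E}.$$
Take expectations. The second term of (4) for the new course is at most $Kq(4w/B_+)^m$, which completes the proof. ∎

### 4.3 Rooms

**Lemma 6.** Consider a chain of scale $w'$, length $\ell'$, radius $B'$, hardness $q$ and error $\delta'$. Let $w\ge10w'$ and $E,b\ge w$, and suppose that
$$V:=wb^{m-1}\ge B'^m,\qquad 20(\ell'+E+Cb\log b)\le w'^2.$$
Then there is a course of scale $w$ and hardness $q$. It has length at most $\ell'+E+Cb\log b$, radius $E+10b$, footprint $CV$, and error
$$\delta'+Cq\Big[\Big(\frac{w'}{B'}\Big)^m+\frac{w^{m+1}}{EV}\Big].$$

*Proof.* Let $H'$ be the profile of the chain and $\xi'$ its endpoint. Note that $B'\le b$.

*Construction.* We specify box half-widths $\varrho(t)\in\mathbb R^m$ and a path $\gamma(t)$ in four phases.

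1. On $[0,t_1]$, where $t_1=4(B'+2w)$, let $\gamma=0$. Every $\varrho_k$ grows from $0$ to $B'+2w$ according to $S$.
2. On $[t_1,t_2]$, where $t_2=t_1+\ell'$, the box is constant. The chain is placed here.
3. On $[t_2,t_3]$, where $t_3=t_2+Cb\log b$, let $\rho(t)$ pass from $(B',\dots,B')$ to $(w,b,\dots,b)$. The logarithms of its entries are interpolated by $S$. Put $\varrho_k=\rho_k+2w$ and $\gamma_k=\rho_k\xi'_k/B'$.
4. Put $t_4=t_3+E$, $t_5=t_4+2w$ and $\ell=t_5+2w$. On $[t_3,\ell]$ the box and $\gamma_2,\dots,\gamma_m$ are constant. Draw an independent exit time $\tau$ uniformly from $[t_3,t_4]$, and set
$$\gamma_1(t)=\gamma_1(t_3)+\psi(t-\tau)-\psi(t-t_5).$$
Here $\psi(z)=z_+^2/(4w)$ for $z\le w$, and $\psi(z)=z/2-w/4$ otherwise.

The first derivatives of all $\varrho_k$ and $\gamma_k$ are at most $1/2$ in absolute value. Their second derivatives are $O(1/w)$. Define
$$A_0=\frac{w'^2}{4}+5t,\qquad A=A_0+2\operatorname{dist}(u,\operatorname{Box}(\varrho))^2+(t-t_4)_+^2,\qquad Q=\|u-\gamma\|^2.$$
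By hypothesis, $A_0\le w'^2/2$. Set
$$H=\begin{cases}\min\{M(A_0,H'(t-t_1,u))+2\operatorname{dist}(u,\operatorname{Box}(\varrho))^2,\ w^2\}&\text{in phase 2},\\ \min\{M(A,Q),\ w^2\}&\text{otherwise.}\end{cases}$$

The definition and monotonicity of $M$ give
$$\min\{M(A,Q),w^2\}=\begin{cases}\min\{A,w^2\}&\text{if }Q\ge4w^2,\\ \min\{Q,w^2\}&\text{if }A\ge2w^2.\end{cases}\tag{5}$$
Near $t_1$ and on $[t_2,\tau]$, the path is at distance at least $2w$ from the complement of the box. At these times we therefore have
$$\min\{M(A,Q),w^2\}=\min\{M(A_0,Q)+2\operatorname{dist}(u,\operatorname{Box}(\varrho))^2,\ w^2\}.\tag{6}$$
Inside the box this is trivial, and outside it follows from (5). By (6) and (P1) for $H'$, the two formulas for $H$ agree near $t_1$ and $t_2$.

*Geometry.* Near $t=0$ we have $A\ge2Q$, so $H=\min\{Q,w^2\}$. The same holds for $t\ge t_5$ by (5), and the path is at rest near $t=\ell$.

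By (3), the support lies within distance $w$ of the box or within distance $2w$ of the path. This gives the radius, and hence (P1). In phase 3, the function $\prod_k(\rho_k+3w)$ is log-convex in $S$ and is $O(V)$ at both ends. This gives the footprint.

*Properties (P2) and (P3).* In phase 2, Lemma 4 gives (P2) inside the box. There $H\le A_0<w^2/10$, so (P3) is vacuous. Outside $\operatorname{Box}(B',\dots,B')$ we have $H=\min\{A,w^2\}$ and $\partial_tA=5$, so both properties hold.

In the other phases, $H$ is a link wherever $Q\le A/2$. Consider a point with $Q>A/2$ and $H<w^2$. Then $A<2w^2$, so $t<t_5$. We have $\|\nabla A\|=O(\sqrt A)$ and $\nabla^2A=O(1)$. The same bounds hold for the derivatives of $Q$ when $Q\le3A/2$, and otherwise $H=A$. So (3) gives the derivative bounds with $\Lambda_1$.

It remains to show that $\mathcal DH\ge4$. Take $e_k=\operatorname{sign}(u_k-\gamma_k)$, except that $e_1=0$ if $\varrho_1<u_1\le\gamma_1$. In this exceptional case the path has left the box, so $\varrho'=0$ and $\gamma_1'=1/2$.

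In every other coordinate or case, $e_k\partial_{u_k}A=|\partial_{u_k}A|$. This is at least the absolute value of the contribution of $\varrho_k'$ to $\partial_tA$. Therefore
$$\partial_tA+e^T\nabla_uA\ge5,$$
$$\partial_tQ+e^T\nabla_uQ=2\sum_k(u_k-\gamma_k)(e_k-\gamma_k')\ge\|u-\gamma\|_1\ge\frac{w'}{\sqrt8}\ge5.$$
By (3), $\mathcal DH\ge35/8$. Thus $H$ is a profile.

*Hardness.* The preview equals $H$ in phase 1. In phase 2 it is given by the formula for $H$, with $H'$ replaced by its preview. Afterwards it equals $\min\{A,w^2\}$. It is independent of $(\xi',\tau)$.

The goal is the union of the shifted goal of the chain with
$$Z_1=\{t_2\le t\le\tau,\ \|u-\gamma(t)\|\le w'\},\qquad Z_2=\{t\ge\tau,\ \|u-\gamma(t)\|\le2w\}.$$
By (5) and (6), $H$ equals the preview outside the goal.

Fix a point $(t,u)$. Before the exit, $\gamma(t)$ is uniform on a box of volume $\prod_k\rho_k\ge B'^m$. So the point lies in $Z_1$ with probability at most $(2w'/B')^m$.

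For $Z_2$, the last $m-1$ coordinates match with probability at most $(4w/b)^{m-1}$. Given $\xi'$, the exit times $\tau\le t$ with $|u_1-\gamma_1(t)|\le2w$ form a set of measure at most $9w$. So the point lies in $Z_2$ with probability at most $Cw^{m+1}/(EV)$. Taking $t=\ell$ also bounds the second term of (4).

Any strategy can be simulated query for query by a strategy for the chain, and its queries are independent of $(\xi',\tau)$. A union bound over its first $q$ queries now gives the stated error. ∎

### 4.4 Folding into a Cube

**Lemma 7.** There are constants $\kappa\ge60$, $\Lambda$ and $c_0>0$, depending only on $d$, with the following property. Consider a course of scale $w=\sqrt{\kappa N}$, length $\ell\le N$, radius $B\le N$, hardness $q$ and error $\delta$. Put $R=(NB^m)^{1/d}$. Then there is a random $\Lambda$-smooth $F:\mathbb R^d\to\mathbb R$ with
$$F(0)=0,\qquad F\ge-2N,\qquad\{F\le0\}\subset[-CR,CR]^d.$$
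Any randomized algorithm making at most $q/2-1$ queries outputs a point with $\|\nabla F\|<c_0$ with probability at most $2\delta$.

*Proof.* Note that $\sqrt N\le w\le B\le R\le N$. Write ambient points as $(s,z)\in\mathbb R\times\mathbb R^m$, and call $s$ the height.

*A tube.* Let $a=C_0B$, where $C_0$ is large, and let $k=\lceil R/B\rceil+1$. Take a self-avoiding path in $a\mathbb Z^d$ which starts at $0$ and rises by two edges. It then sweeps through $k$ successive horizontal layers of $k^m$ points each, and rises by two more edges. Since $(R/B)^d=N/B$, its length is between $C_0N$ and $CN$.

Add $R/N$ times the path parameter to the height. This cannot decrease any distance between its points, because the height was nondecreasing. Continue the path straight at both ends, convolve it with a symmetric mollifier supported in $[-a/10,a/10]$, and parametrize the original portion by arclength.

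We obtain a curve $\Gamma$ of length between $3N$ and $CN$ in $[-CR,CR]^d$. It starts at $0$ and is vertical for a length $a$ at each end. Its height $\Gamma_s$ satisfies $\Gamma_s'\ge R/(2N)$. With constants independent of $C_0$,
$$\|\Gamma''\|\le C/a,\qquad\|\Gamma'''\|\le C/a^2,\qquad\|\Gamma(t)-\Gamma(t')\|\ge c\min\{|t-t'|,a\}.$$
For the last bound, a parameter interval shorter than $a/2$ involves at most two consecutive edges. Over longer intervals the lattice points are at least $a/\sqrt8$ apart, and mollifying moves each by at most $a/10$.

Transport the horizontal coordinate vectors along $\Gamma$ by $\nu_j'=-(\Gamma''^T\nu_j)\Gamma'$. This is the parallel frame of [15]. Define
$$\Psi(t,u)=\Gamma(t)+\sum_ju_j\nu_j(t),\qquad\|u\|_\infty\le2B.$$
For large $C_0$, the vector $\partial_t\Psi$ is $\Gamma'$ times a factor in $[1/2,3/2]$. So $\partial\Psi$ and its inverse are bounded, and the second derivatives of $\Psi$ are $O(1/B)$.

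The map $\Psi$ is also injective. If $y=\Psi(t,u)=\Psi(t',u')$, then $|t-t'|=O(B)$. On the interval between them, $(y-\Gamma)^T\Gamma'$ is strictly decreasing and vanishes at both ends. Hence $t=t'$ and $u=u'$.

We call the image of $\Psi$ the *tube*. It lies in $\{s\ge0\}$, and $\Psi$ is the identity near $t=0$.

*The function.* Let $\omega=20N/R\le20\sqrt N$. Choose $s_1=CR$ so that
$$W(s,z)=\sum_j\Big[\big(z_j-\tfrac{s+s_1}2\big)_+^2+\big(-z_j-\tfrac{s+s_1}2\big)_+^2\Big]$$
vanishes near the tube.

Let $A_*(s)$ equal $w^2/4$ for $s\le-s_1-\omega-1$, have second derivative $1$ from there until $-s_1$, and have slope $\omega+1$ afterwards. Put
$$F_0(s)=A_*(0)+\omega s,\qquad \bar A(t)=F_0(\Gamma_s(t))+t.$$
The function $\bar A$, and the function $A_*$ on $s\le0$, take values in $[w^2/4,w^2/4+CN]$. This $C$ does not depend on $\kappa$. We choose $\kappa$ so that these values are at most $w^2/2$. Also $11\le\bar A'=O(w)$ and $|\bar A''|=O(\omega/B)=O(1)$, so Lemma 4 applies to $\bar A$.

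Extend $H$ to $t\ge\ell$ by $\min\{\|u-\xi\|^2+(t-\ell)^2,w^2\}$. Let $\chi(u)\in[0,1]$ equal $1$ for $\|u\|_\infty\le B$ and $0$ for $\|u\|_\infty\ge3B/2$, with $j$th derivatives $O(B^{-j})$ for $j=1,2$. Define
$$F(s,z)=\begin{cases}-s+M(A_*(s),\|z\|^2)+W(s,z)&\text{if }s\le0,\\ F_0(s)+W(s,z)&\text{if }s\ge0\text{, outside the tube.}\end{cases}$$
In the tube, with $\Psi_s$ the height of $\Psi$, define
$$F(\Psi(t,u))=-t+M(\bar A(t),H(t,u))+(1-\chi(u))\,\omega\,(\Psi_s(t,u)-\Gamma_s(t)).$$

These formulas agree near $s=0$, and near the sides and the vertical far end of the tube. In tube coordinates the gradient is $O(w+\omega)=O(B)$ and the Hessian is $O(1)$. The chain rule and (3) show that $F$ is $\Lambda$-smooth.

We have $F(0)=0$, and $F>0$ except at points of the tube with $H<w^2$. At those points $F\ge-t\ge-2N$.

*Stationary points.* We have $\partial_sW\le0$, and $\partial_{z_j}W$ has the sign of $z_j$. Moreover, $\partial_sW=-\frac12\|\nabla_zW\|_1$ for $s\ge-s_1$, and $|\partial_{z_j}W|\ge2|z_j|$ for $s\le-s_1$. We consider the following cases, using $s$ as the time coordinate in $\mathcal D$.

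- If $s\le0$ and $\|z\|^2\le A_*/2$, then $\partial_sF\le-1$.
- At the other points with $s\le-s_1$, we have $\|\nabla_zF\|\ge2\|z\|\ge1$.
- At the other points with $-s_1\le s\le0$, (3) gives $\mathcal DF\ge-1+35/8$.
- If $s\ge0$ and the point is outside the tube, then $\mathcal DF\ge\omega$.
- In the tube where $H=w^2$, we have $F\circ\Psi=\chi F_0(\Gamma_s)+(1-\chi)F_0(\Psi_s)$. Its $t$-derivative is at least $\omega\Gamma_s'/2\ge5$.
- In the tube where $H<w^2$ and $t\le\ell$, Lemma 4 gives $\|\nabla(F\circ\Psi)\|_1\ge1$.

Thus, for a suitable $c_0$, every point with $\|\nabla F\|<c_0$ has the form $\Psi(t,u)$ with $t\ge\ell$ and $\|u-\xi\|<w$. For such a point, $(\ell,u)\in Z$.

*Reduction.* Fix the random seed of the algorithm, and count its output as a last query. Simulate a query at $\Psi(t,u)$ by querying the preview at $(\min\{t,\ell\},u)$. Queries outside the tube need no information about the course, so for these we query an arbitrary point.

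The simulation gives the true germs of $F$ until it first meets $Z$. Success therefore implies $T\le q/2$. By (4), this has probability at most $2\delta$. ∎

### 4.5 Choice of Parameters

An *$N$-chain* is a chain of scale $\sqrt{\kappa N}$ and length at most $N$. Below, Lemma 6 is always applied to an $N'$-chain and gives a length of at most $3N'$. Its length condition then holds because $\kappa\ge60$.

**Proposition 1.** Let $d\ge7$. For all large $N$ there is an $N$-chain with hardness at least $cN$, error at most $1/5$, and radius $O(N^{(m+3)/(2m)})$.

*Proof.* We first construct $N$-chains of radius $N^{0.76}$, hardness $q\in[cN,N]$ and error at most $1/10$. The polynomial slack in this radius makes the losses summable.

Fix a large $N_1$. For $N_1^{0.77}\le N\le N_1$, apply Lemma 5 with $K=1$ to the trivial course. This gives hardness $1$ and error $0$.

For $N>N_1$, take the chain already constructed for $N'=N^{0.77}$. Denote its hardness by $q'$. Apply Lemma 6 with
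$$w=\sqrt{\kappa N},\qquad E=N^{0.76}/4,\qquad V=N^{0.76m-1.01}.$$
Since $m\ge6$, we have $V\ge N^{0.5852m}=B'^m$ and $V\ge w^m$, so $b\ge w$. Also $b=O(N^{0.76-0.75/(m-1)})$.

The resulting course has length at most $N'+O(N^{0.76})$ and radius at most $N^{0.76}/2$. The added error is
$$O\big(N'^{\,1-0.26m}+N^{1.52-0.26m}\big)=O(N^{-0.04}).$$

Now apply Lemma 5 with $B_+=N^{0.76}$ and $K=\lfloor N/(N'+CN^{0.76})\rfloor$. This adds an error of $O(NV/B_+^m)=O(N^{-0.01})$. The new hardness satisfies $q\le N$ and
$$q/N\ge(1-O(N^{-0.01}))\,q'/N'.$$
Along the recursion, the sum of the terms $N^{-0.01}$ is $O(N_1^{-0.01})$. So for large $N_1$ the error stays below $1/10$, and $q/N\ge1/(2N_1)$.

To reach the stated radius we use one more level. Take the chain just constructed for $N'=N^{(m+3)/(2m)}\le N^{3/4}$. Apply Lemma 6 with $w=\sqrt{\kappa N}$, $E=N'$ and $V=C_1w^{m+1}$. This is allowed because
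$$B'^m=N^{0.38(m+3)}\le N^{(m+1)/2}.$$
Moreover $b=O(N^{m/(2m-2)})$, so $b\log b=o(N')$. The length is at most $3N'$, the radius is at most $2N'$, and the added error is $o(1)+C/C_1$.

Finally, apply Lemma 5 with $B_+=C_2N'$ and $K=\lfloor N/((3+6C_2)N')\rfloor$. This adds an error of at most $CNV/B_+^m\le CC_1/C_2^m$. Choose $C_1$ large, and then $C_2$ large. The hardness is at least $cN$. ∎

In lower dimensions, the radius must be increased gradually.

**Lemma 8.** Suppose a course has length and radius at most $\bar\ell$, with $qv\le\bar\ell^m$. Let $\bar\ell N^{\beta}\le\ell_+\le N$ for a fixed $\beta>0$. As $N\to\infty$, there is a chain of the same scale and of length at most $\ell_+$, with hardness $q_+$ and radius $B_+$ satisfying
$$q_+=q\,(\ell_+/\bar\ell)\,N^{o(1)},\qquad B_+^m=\bar\ell^m(\ell_+/\bar\ell)\,N^{o(1)},\qquad q_+w^m=o(B_+^m).$$
Its error exceeds the original one by $o(1)$.

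*Proof.* Apply Lemma 5 repeatedly with $K=\lceil e^{\sqrt{\log N}}\rceil$, using the radius $B_j=\bar\ell(K^j\log N)^{1/m}$ in step $j$. Since $m\ge2$, the length after $J$ steps is at most
$$K^J\Big(\bar\ell+6\sum_{j\le J}B_jK^{1-j}\Big)\le CK^{J+1}\bar\ell\log N.$$
Take the largest $J$ for which the right side is at most $\ell_+$. Then $K^J=(\ell_+/\bar\ell)N^{o(1)}$ and $J\le\sqrt{\log N}$. Each step adds an error of $O(1/\log N)$, and $K^Jqw^m\le B_J^m/\log N$. ∎

Call $\alpha>0$ *attainable* if, as $N\to\infty$, there are $N$-chains with error $o(1)$ such that
$$q=N^{\alpha+o(1)},\qquad B^m=N^{\alpha+\max\{\alpha,1/2\}+d/2-1+o(1)},\qquad qw^m=o(B^m).$$

**Proposition 2.** For $3\le d\le5$, the exponent $(d+2)/8$ is attainable. For $d=6$, every $\alpha\in(0,1)$ is attainable.

*Proof.* Every $\alpha\le1/2$ is attainable, by Lemma 8 applied to the trivial course with $\bar\ell=2w$ and $\ell_+=N^{1/2+\alpha}$.

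Let $\alpha'<1$ be attainable, with $\alpha'\le d/6$. Put
$$\lambda=\frac{d}{2d-4\alpha'}\le\frac34,\qquad \alpha=\phi(\alpha'):=1-\lambda(1-\alpha'),\qquad p=\alpha+\frac d2-1.$$
Direct calculation gives
$$\alpha>\tfrac12,\qquad p+\lambda\alpha'=\lambda m,\qquad \lambda\big(\alpha'+\max\{\alpha',\tfrac12\}+\tfrac d2-1\big)\le p.\tag{7}$$
The last inequality is equivalent to $4\alpha'+\max\{2\alpha',1\}\le d$. It holds because $\alpha'\le d/6$ and $d\ge3$.

Take the $N'$-chain with exponent $\alpha'$, where $N'=N^\lambda$, and let $q'$ be its hardness. Apply Lemma 6 with
$$w=\sqrt{\kappa N},\qquad E=N',\qquad V=\max\{B'^m,\ q'w^{m+1}(\log N)/E\}.$$
By (7), $V=N^{p+o(1)}$. Since $\alpha>1/2$, we have $m/2<p<\lambda(m-1)+1/2$. Hence $b\ge w$ and $b\log b=o(N')$.

The added error is $o(1)$, and the length and radius are at most $3N'$. By (7), the product of hardness and footprint is $N^{\lambda m+o(1)}$. So Lemma 8 applies with $\bar\ell=N^{\lambda+o(1)}$ and $\ell_+=N$. It gives hardness $N^{\alpha+o(1)}$ and
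$$B^m=N^{\lambda m+1-\lambda+o(1)}=N^{\alpha+p+o(1)}.$$
Thus $\phi(\alpha')$ is attainable.

The map $\phi$ is continuous, with $\phi(0)=1/2$ and $\phi(\alpha')-\alpha'\ge(1-\alpha')/4$. So if all of $(0,a]$ is attainable, where $a\le d/6$ and $a<1$, then so is all of $(0,\phi(a)]$. For $d=6$, iterating gives every exponent below $1$. For $d\le5$, it gives $d/6$ after finitely many steps, and then $\phi(d/6)=(d+2)/8$. ∎

*Proof of Theorem 2.* Apply Lemma 7 to one of the chains above, all of which have $B\le N$ for large $N$. Put $L'=L/\Lambda$ and $\epsilon'=\epsilon/c_0$, and define
$$f(\theta)=f_0+\frac{\epsilon'^2}{L'}\,F\Big(\frac{L'\theta}{\epsilon'}\Big).$$
This function is $L$-smooth, and $\|\nabla f\|<\epsilon$ exactly where $\|\nabla F\|<c_0$. If $N\le cP_1$, then $f\ge f_0/2$. If $R\le cP_2$, its level set lies in $[-D,D]^d$. An algorithm making at most $q/2-1$ queries succeeds with probability at most $2/5$.

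For $d\ge7$, Proposition 1 gives $q\ge cN$ and $R^d=O(N^{(d+4)/2})$. Take $N=c\min\{P_1,P_2^{2d/(d+4)}\}$.

For $d\le6$, Proposition 2 gives $q=N^{\alpha+o(1)}$ and $R^d=N^{2\alpha+d/2+o(1)}$. Here $\alpha=(d+2)/8$, or $\alpha$ is arbitrarily close to $1$ when $d=6$. Take
$$N=\min\{P_1,P_2^{2d/(4\alpha+d)}\}^{1-\zeta/2}.$$
At $\alpha=(d+2)/8$ we have $2\alpha d/(4\alpha+d)=d(d+2)/(6d+4)$, which gives the stated bound.

It remains to realize $f$ as a bilevel objective. Let $r=\sqrt f$, $n=1$, $x_1=0$, $\mathcal J=0$, and
$$\Phi_1(x,\theta)=\tfrac12(x-r(\theta))^2,\qquad x\in\mathbb R.$$
Then (1) equals $f$, and the lower-level problem has condition number $1$. A nonnegative $L$-smooth function satisfies $\|\nabla f\|^2\le2Lf$. Hence $\|\nabla r\|\le\sqrt{L/2}$ and $\|\nabla^2r\|\le L\sqrt{2/f_0}$. So the assumptions of [1] hold, with constants independent of $\epsilon$. Any query to $\Phi_1$ or its derivatives at $(x,\theta)$ can be answered from the germ of $f$ at $\theta$. ∎

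*Proof of Corollary 2.* Combine Theorem 2 with Theorem 1 and Markov's inequality. For unrestricted $D$, plain descent is deterministic and uses $O(P_1)$ evaluations. ∎

## 5 Conclusion

For a fixed number $d\ge7$ of parameters, the optimal evaluation complexity under the assumptions of [1] is $\Theta(\epsilon^{-2d/(d+4)})$. Inexact function values attain this order, and exact derivatives cannot improve it. The same exponent is optimal for $d=6$. The exponent $2$ becomes optimal for $d\ge7$ once the level set may have size of order $\epsilon^{-4/d}$.

Several questions remain. Our bounds do not match for $d=3,4,5$. For deterministic algorithms on a bounded level set, our lower bound applies, but our algorithm does not. Corollary 1 exceeds the lower bound on lower-level work by a logarithm when $d\ge7$. Finally, the constants in Algorithm 1 grow exponentially with $d$, so we make no claim that it outperforms trust-region methods in practice.
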